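# Unstable intersections of compacta in dimension five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ and $Y$ be compact metric spaces. Under which conditions can any two maps $X\to\mathbb R^n\leftarrow Y$ be pulled apart by arbitrarily small changes? The unstable intersection conjecture predicts that this is possible precisely when $\dim(X\times Y)<n$. Work of Dranishnikov, Levin and others left a single case open: $n=5$, $\dim X=\dim Y=3$, $\dim(X\times Y)=4$. We prove this case, and with it the conjecture. As in Nielsen coincidence theory in positive codimension, we work with the coincidence locus itself rather than with its homology class. We turn it into a closed framed 1-manifold and then remove its components one at a time.

## 1. Introduction and statement of results

In what follows $X$ and $Y$ are compacta, i.e. compact metrizable spaces, and $\dim$ stands for covering dimension.

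**Definition 1.1.** The compacta $X$ and $Y$ *intersect unstably* in $\mathbb R^n$ if every pair of maps $f:X\to\mathbb R^n$, $g:Y\to\mathbb R^n$ can be approximated uniformly by pairs of maps with disjoint images.

**Question.** Which pairs of compacta have this property?

By general position it suffices that $\dim X+\dim Y<n$. However, the dimension of a product of compacta can be smaller than the sum of the dimensions. The expected answer is the following.

**Conjecture 1.2** (unstable intersection conjecture). *$X$ and $Y$ intersect unstably in $\mathbb R^n$ if and only if $\dim(X\times Y)<n$.*

The necessity of this condition is due to Dranishnikov and West [DW]. Sufficiency was proved in complementary dimensions (cf. [DRS 1], [S]), then in the metastable range ([DRS 2], [ST]), and then whenever $\dim X,\dim Y\le n-3$ (Dranishnikov [D 3]). Finally Levin [L] established the conjecture in all cases except
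$$n=5,\qquad \dim X=\dim Y=3,\qquad \dim(X\times Y)=4 .$$
To our knowledge this case has remained open since then.

We call the pair $(X,Y)$ *admissible* if
$$\dim X\le 3,\qquad \dim Y\le 3,\qquad \dim(X\times Y)\le 4. \tag{1.3}$$
This condition is symmetric and passes to closed subsets.

**Theorem 1.4.** *Every admissible pair of compacta intersects unstably in $\mathbb R^5$.*

Together with [DW] and [L] this yields

**Corollary 1.5.** *Conjecture 1.2 holds for all compacta and all $n$.*

**Example.** For each prime $p$ there is a 3-dimensional compactum $X_p$ of cohomological dimension 3 over $\mathbb Z/p$ and 1 over $\mathbb Z[1/p]$ (cf. [D 4]). If $p\ne q$, then $\dim(X_p\times X_q)=4$. So these two 3-dimensional spaces can always be moved apart in $\mathbb R^5$. ∎

One step of our argument resembles Koschorke's coincidence theory in arbitrary codimensions [K], which builds on the work of Hatcher and Quinn [HQ]. There a coincidence set is retained as a closed manifold, together with a description of its normal bundle and with path data.

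Now $f(X)\cap g(Y)$ is the image of the coincidence set of the maps $(x,y)\mapsto f(x)$ and $(x,y)\mapsto g(y)$. When $X$ and $Y$ are replaced by 3-dimensional polyhedra, this set is generically a graph. In §6 we use (1.3) to move it off all singular strata. It then becomes a closed 1-manifold whose normal bundle splits into two trivial plane bundles.

The Whitney trick of [HQ] cannot be used to remove this manifold, since both codimensions equal 2. Instead, the normal splitting leads to a local problem.

**Definition 1.6.** Let $W$ be a compact manifold and let $L_1,L_2\subset\partial W$ be disjoint compact sets. Two maps $\alpha:A\to L_1$ and $\beta:B\to L_2$, defined on closed subsets $A\subset X$ and $B\subset Y$, are *separable in $W$* if they have extensions $F:X\to W$ and $G:Y\to W$ such that
$$(F(X)\cup L_1)\cap(G(Y)\cup L_2)=\varnothing .$$

**Theorem 1.7.** *Let $(X,Y)$ be admissible, and put*
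$$W=S^1\times D^2\times D^2,\qquad L_1=S^1\times S^1\times 0,\qquad L_2=S^1\times 0\times S^1 .$$
*If $\alpha:A\to L_1$ extends to a map $X\to S^1\times D^2\times 0$ and $\beta:B\to L_2$ extends to a map $Y\to S^1\times 0\times D^2$, then $\alpha$ and $\beta$ are separable in $W$.*

The proof (§5) trades the circle $S^1\times0\times0$ for finitely many isolated crossings, and each of these is reduced to a problem in the 4-ball. At that stage we use the fundamental group of a complement and an obstruction with twisted coefficients (§§3 and 4).

**Remark 1.8.** Several of our tools are familiar. The finger moves in §6 are van Kampen's [vK], and their use for compacta with a small product goes back to the early work on Conjecture 1.2 (cf. [S], [DRS 1]). Casson's finger moves [C] were applied to this problem in $\mathbb R^4$ in [DRS 1]. For finite groups, Lemma 3.1 is a special case of a theorem of Dydak and Levin [DL]. The new steps are the reduction to circles, Theorem 1.7, and Propositions 3.2 and 5.1 on which it rests.

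**Convention.** We use Čech cohomology, with integer coefficients unless others are shown. A compact pair of dimension $\le d$ is an inverse limit of polyhedral pairs of dimension $\le d$. Cohomology classes, and homotopy classes of maps into CW-complexes, come from finite stages of such a system. Hence obstruction theory applies to compacta. Borsuk's homotopy extension theorem is used freely.

## 2. Cohomological dimension and slices

For the standard facts in this section see [D 4]. Given an abelian group $G$, the inequality $\dim_G Z\le k$ means that $H^j(Z,C;G)=0$ for all closed $C\subset Z$ and all $j>k$. Equivalently, $K(G,k)$ is an absolute extensor for $Z$.

The *Bockstein groups* are $\mathbb Q$, $\mathbb Z_{(p)}$, $\mathbb Z/p$ and $\mathbb Z/p^\infty$, for $p$ prime. On every compactum
$$\dim_{\mathbb Q}\le\dim_{\mathbb Z_{(p)}},\qquad \dim_{\mathbb Z/p^\infty}\le\dim_{\mathbb Z/p}\le\dim_{\mathbb Z_{(p)}},\qquad \dim_{\mathbb Z/p}\le\dim_{\mathbb Z/p^\infty}+1. \tag{2.1}$$

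**Fact 2.2** (Bockstein). For an abelian group $T\neq 0$, the number $\dim_TZ$ is the supremum of $\dim_GZ$ over the following groups $G$:

- $\mathbb Q$, if $T$ is not a torsion group;
- $\mathbb Z_{(p)}$, if $T/\operatorname{Tor}T$ is not $p$-divisible;
- $\mathbb Z/p^\infty$, if $T$ has $p$-torsion;
- $\mathbb Z/p$, if the $p$-primary torsion of $T$ is not divisible.

**Lemma 2.3.** *Let $(X,Y)$ be admissible.*

(a) *If $\dim_{\mathbb Q}X=3$, then $\dim_{\mathbb Q}Y\le1$.*

(b) *If $\dim_{\mathbb Z/p}X=3$, then $\dim_{\mathbb Z/p}Y\le1$.*

(c) *If $\dim_{\mathbb Z/p^\infty}X=3$, then $\dim_{\mathbb Z_{(p)}}Y\le1$.*

(d) *If $\dim_{\mathbb Z_{(p)}}X=3$ and $\dim_{\mathbb Q}X\le2$, then $\dim_{\mathbb Z/p^\infty}Y\le1$.*

*Proof.* Put $T=H^3(X,A)$ for a closed set $A\subset X$. By the Künneth formula, $H^j(Y,B;T)$ is a direct summand of $H^{3+j}((X,A)\times(Y,B))$. Hence $\dim_TY\le1$.

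Since $\dim X\le 3$, we have $\dim_GX=3$ precisely if $T\otimes G\ne0$ for some $A$. For such an $A$ the four hypotheses imply, respectively, that $T$ is not a torsion group, that $T$ is not $p$-divisible, that $T/\operatorname{Tor}T$ is not $p$-divisible, and that $T$ has $p$-torsion. Now apply 2.2 and (2.1). ∎

**Definition 2.4.** A closed set $X_0\subset X$ is a *slice* of $X$ if $\dim X_0\le2$ and if $\dim_GX_0\le1$ for every Bockstein group $G$ with $\dim_GX\le2$.

For a slice $X_0$, a closed set $A_0\subset X_0$ and a Bockstein group $G$ we therefore have
$$H^2(X_0,A_0)\otimes G\ne0\quad\Longrightarrow\quad\dim_GX\ge3. \tag{2.5}$$

**Proposition 2.6.** *Assume $\dim X\le3$.*

(i) *Any two disjoint closed subsets of $X$ are separated by a slice.*

(ii) *Given $\theta:X\to S^1$, there is a slice $X_0$ with the following property. For every neighbourhood $V$ of $X_0$ and every $c\in S^1$, the map $\theta$ is homotopic to a map which has the constant value $c$ outside $V$.*

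*Proof.* We use two theorems of Dranishnikov.

- [D 1]: A simply connected CW-complex $L$ is an absolute extensor for a finite-dimensional compactum $X$, provided $\dim_{H_i(L)}X\le i$ for all $i>0$.
- [D 2]: If the join $K_1*K_2$ of countable CW-complexes is an absolute extensor for a compactum $X$, then $X=E_1\cup E_2$, where $K_i$ is an absolute extensor for $E_i$.

Let $K$ be the wedge of $S^2$ and of the spaces $K(G,1)$, for all Bockstein groups $G$ with $\dim_GX\le2$. The first theorem applies to the suspension $S^0*K$. So $X=E_1\cup E_2$, where $\dim E_1\le0$ and $K$ is an absolute extensor for $E_2$.

The two given closed sets can be separated by a closed set $X_0$ which misses the zero-dimensional set $E_1$. Then $K$, and hence each of its wedge summands, is an absolute extensor for $X_0$. This proves (i).

For (ii) choose a closed arc $J\subset S^1$. Let $X_0$ be a slice of $\theta^{-1}(J)$ which separates the preimages of the two endpoints. It is also a slice of $X$. Given $V$, there is a map $\theta^{-1}(J)\to J$ which agrees with $\theta$ over the endpoints and takes only endpoint values outside $V$. Extend it by $\theta$, and compose with a selfmap of $S^1$ of degree one which sends $S^1-\operatorname{int}J$ to $c$. ∎

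## 3. Maps into Moore spaces

Let $M_n=S^1\cup_n e^2$, so that $\pi_1(M_n)=\mathbb Z/n$. For $t\in\mathbb Z/n$ let $\ell_t:S^1\to S^1\subset M_n$ be a loop which represents $t$.

**Lemma 3.1.** *Assume $\dim Y\le3$. Let $\Gamma$ be isomorphic to a subgroup of $\mathbb Q/\mathbb Z$, with $\dim_\Gamma Y\le1$, and let $t\in\Gamma$. Let $\beta:B\to S^1$ be defined on a closed subset of $Y$. Then there is a finite subgroup $\mathbb Z/n\subset\Gamma$ containing $t$ such that $\ell_t\circ\beta$ extends to a map $Y\to M_n$.*

*Proof.* The map $\beta$ and the element $t$ determine a class in $H^1(B;\Gamma)$. Its coboundary lies in $H^2(Y,B;\Gamma)=0$, so it vanishes already with coefficients in some finite subgroup $\mathbb Z/n$ containing $t$. Let $K=K(\mathbb Z/n,1)$ be the infinite lens space, with 1-skeleton $S^1$ and 2-skeleton $M_n$. Then $\ell_t\circ\beta$ extends to a map $h:(Y,B)\to(K,S^1)$.

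The homotopy fibre of $M_n\subset K$ is the universal covering space of $M_n$. Its first nontrivial homotopy group is $\Lambda=\pi_2(M_n)\cong\mathbb Z^{n-1}$. Since $\dim Y\le3$, the only obstruction to compressing $h$ into $M_n$ relative to $B$ is the pullback of a universal class
$$k\in H^3(K,S^1;\Lambda)\cong H^3(\mathbb Z/n;\Lambda)$$
with twisted coefficients. This group is annihilated by $n$. So it suffices to show that $H^3(Y,B;h^*\Lambda)$ has no $p$-torsion when $p$ divides $n$.

For such $p$ we have $\dim_{\mathbb Z/p^\infty}Y\le1$, by 2.2. Cover $Y$ by closed sets $Y_1,\dots,Y_s$ over which $h^*\Lambda$ is constant, and put $B_i=B\cup Y_1\cup\dots\cup Y_i$. By excision $H^2(B_i,B_{i-1};h^*\Lambda\otimes\mathbb Z/p^\infty)=0$ for all $i$. Hence $H^2(Y,B;h^*\Lambda\otimes\mathbb Z/p^\infty)=0$. It follows that $H^3(Y,B;h^*\Lambda)$ injects into $H^3(Y,B;h^*\Lambda\otimes\mathbb Z[1/p])$, which has no $p$-torsion. ∎

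**Proposition 3.2.** *Let $(X,Y)$ be admissible, let $X_0$ be a slice of $X$, and let $a\in H:=H^2(X_0,A_0)$ for some closed $A_0\subset X_0$. Let $\beta:B\to S^1$ be defined on a closed subset of $Y$. Then there are a finite connected 2-complex $N$ and a loop $\ell:S^1\to N$ such that*

(i) *$\ell\circ\beta$ extends to a map $Y\to N$; and*

(ii) *some homomorphism $H_1(N)\to H$ takes $[\ell]$ to $a$.*

*Proof.* Extend $\beta$ to a map $\psi:Y\to D^2$. Choose disjoint discs $D_1,D_2$ in the interior of $D^2$, and put $(Y_i,B_i)=\psi^{-1}(D_i,\partial D_i)$. We claim that there is a decomposition
$$a=ma_1+t,\qquad m\in\mathbb Z,\quad a_1\in H,\quad t\in\Gamma\subset H, \tag{3.3}$$
with the following two properties:

- the $m$-th power of $\psi:B_1\to\partial D_1=S^1$ extends over $Y_1$;
- $\Gamma$ is isomorphic to a subgroup of $\mathbb Q/\mathbb Z$, and $\dim_\Gamma Y\le1$.

*First case: $\dim_{\mathbb Q}X\le2$.* By (2.5), $H$ is a torsion group. Put $m=0$ and $t=a$, and let $t_p$ be one of the finitely many nonzero primary components of $t$. Then $H\otimes\mathbb Z_{(p)}\neq0$, so $\dim_{\mathbb Z/p^\infty}Y\le1$ by (2.5) and 2.3(d).

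If $H$ is $p$-divisible, let $\Gamma_p\cong\mathbb Z/p^\infty$ be a subgroup of $H$ containing $t_p$. Otherwise $\dim_{\mathbb Z/p}Y\le1$ by (2.5) and 2.3(b), and we let $\Gamma_p$ be generated by $t_p$. Take $\Gamma=\bigoplus\Gamma_p$.

*Second case: $\dim_{\mathbb Q}X=3$.* Then $\dim_{\mathbb Q}Y\le1$ by 2.3(a). Let $R\subset\mathbb Q$ be obtained from $\mathbb Z$ by inverting the primes $p$ with $\dim_{\mathbb Z_{(p)}}Y\ge2$. By 2.2, $\dim_RY\le1$, and hence $H^2(Y_1,B_1)\otimes R=0$. So the obstruction to extending $\psi|B_1$ to a map $Y_1\to S^1$ is annihilated by a product $m$ of such primes.

If $p$ divides $m$, then $H\otimes\mathbb Z/p^\infty=0$ by 2.3(c) and (2.5). Thus $H/\operatorname{Tor}H$ is $m$-divisible, and $a=ma_1+t$ with a torsion element $t$.

If $H$ is $p$-divisible, then its $p$-primary torsion is divisible, and the component $t_p$ can be absorbed into $ma_1$. For each remaining nonzero component we have $\dim_{\mathbb Z/p}Y\le1$, by (2.5) and 2.3(b). So we may take $\Gamma$ to be generated by $t$. This establishes (3.3).

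Now apply Lemma 3.1 to $\psi|B_2$ on $Y_2$, and put $N=S^1\vee M_n$. Map the twice punctured disc $D^2-\operatorname{int}(D_1\cup D_2)$ to $N$ so that $\partial D_1$ goes $m$ times around the first summand and $\partial D_2$ is mapped by $\ell_t$. Let $\ell$ be the restriction to $\partial D^2$.

The composite with $\psi$ extends over $Y_1$ and over $Y_2$, and this proves (i). For (ii), map $H_1(N)=\mathbb Z\oplus\mathbb Z/n$ to $H$ by sending $1\in\mathbb Z$ to $a_1$ and by the inclusion $\mathbb Z/n\subset\Gamma$. ∎

## 4. The Hopf link in the 4-ball

We begin with two general properties of Definition 1.6.

**Lemma 4.1.** (i) *Separability depends only on the homotopy classes of $\alpha:A\to L_1$ and $\beta:B\to L_2$.*

(ii) *Let $W$ lie in the interior of a manifold $W'$ of the same dimension. Let $f:X\to W'$ and $g:Y\to W'$ satisfy $f(X)\cap\partial W\subset L_1$ and $g(Y)\cap\partial W\subset L_2$. Suppose that $f|f^{-1}(\partial W)$ and $g|g^{-1}(\partial W)$ are separable in $W$, as partial maps of $f^{-1}(W)$ and $g^{-1}(W)$. Then $f$ and $g$ can be redefined on these two preimages, with values in $W$, so that their images have no common point in $W$.*

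*Proof.* For (i), choose disjoint open neighbourhoods of $F(X)\cup L_1$ and $G(Y)\cup L_2$ in $W$, and extend the given homotopies inside them. For (ii), insert the extensions $F$ and $G$. The new images meet $W$ inside $F(f^{-1}W)\cup L_1$ and $G(g^{-1}W)\cup L_2$, respectively. ∎

Write $D^4=D^2\times D^2$, and let
$$S_1=S^1\times0,\qquad S_2=0\times S^1$$
be the components of the Hopf link in $\partial D^4$.

**Lemma 4.2.** *Let $P$ be a compact polyhedron of dimension $\le2$ which contains $S^1$ as a subpolyhedron. Let $u\in H^2(P,S^1)$ be the coboundary of the generator of $H^1(S^1)$. Then there is a piecewise linear map $j:P\to D^4$ which identifies $S^1$ with $S_1$ and sends $P-S^1$ into the interior, such that*
$$\pi_1(D^4-j(P))\cong H^2(P,S^1),$$
*with the loop $S_2$ corresponding to $u$.*

*Proof.* Choose $j$ in general position, so that it is injective except for finitely many double points. The group $\pi_1(D^4-j(P))$ is generated by finitely many meridians of 2-simplices, joined to the base point by suitable arcs.

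Given two such meridians, push a finger from the first simplex along these arcs through the second simplex. This creates two double points, and it changes the fundamental group of the complement by adding the relation that the two meridians commute [C]. After finitely many such moves the group is abelian.

By Alexander duality it is then isomorphic to $H^2(j(P),S_1)\cong H^2(P,S^1)$. The loop $S_2$ bounds the disc $0\times D^2$. So it corresponds, up to a sign which we absorb into the isomorphism, to the pullback of the generator of $H^2(D^2,S^1)$ under the first projection. This pullback is $u$. ∎

**Proposition 4.3.** *Let $(X,Y)$ be admissible and let $X_0$ be a slice of $X$. Then any maps $\alpha:A_0\to S_1$ and $\beta:B\to S_2$, defined on closed subsets of $X_0$ and $Y$, are separable in $D^4$ (as partial maps of $X_0$ and $Y$).*

*Proof.* Let $a\in H^2(X_0,A_0)$ be the coboundary of the class of $\alpha$. Choose $N$, $\ell$ and the homomorphism $H_1(N)\to H^2(X_0,A_0)$ as in Proposition 3.2.

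Write $(X_0,A_0)$ as an inverse limit of polyhedral pairs $(P_i,R_i)$ of dimension $\le2$. For large $i$, the map $\alpha$ factors up to homotopy through a simplicial map $R_i\to S^1$. Use it to attach $P_i$ to $S^1$. Up to homotopy equivalence relative to $S^1$, the result is a polyhedron $P$ as in Lemma 4.2, with $H^2(P,S^1)=H^2(P_i,R_i)$. Moreover $\alpha$ extends to a map $X_0\to P$.

The group $H_1(N)$ is finitely presented. Hence, if $i$ is large enough, our homomorphism lifts to a homomorphism $H_1(N)\to H^2(P,S^1)$ which takes $[\ell]$ to $u$.

Let $j$ be as in Lemma 4.2, and put $K=D^4-j(P)$. Since $N$ is 2-dimensional, the composite $\pi_1(N)\to H_1(N)\to\pi_1(K)$ is induced by a map $N\to K$. This map carries $\ell$ to a loop homotopic to $S_2$. By 3.2(i) and homotopy extension, $\beta$ extends to a map $G:Y\to K$. The composite $F:X_0\to P\to D^4$ extends $\alpha$. Finally $F(X_0)\cup S_1\subset j(P)$, whereas $G(Y)\cup S_2\subset K$. ∎

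## 5. Isolated crossings and circles

First we treat a transverse crossing of a 2-disc and a 3-disc in dimension 5.

**Proposition 5.1.** *Let $(X,Y)$ be admissible, and put*
$$W=[-1,1]\times D^4,\qquad L_1=\{0\}\times S_1,\qquad L_2=\partial\big([-1,1]\times0\times D^2\big).$$
*Then any maps $\alpha:A\to L_1$ and $\beta:B\to L_2$ are separable in $W$.*

*Proof.* Write $\beta=(\theta,0,\psi)$. By 2.6(i) there is a slice $Y_0$ of $Y$ which separates $\theta^{-1}(-1)$ from $\theta^{-1}(1)$. Choose $\theta_1:Y\to[-1,1]$ such that $\theta_1=\pm1$ on $\theta^{-1}(\pm1)$ and $\theta_1^{-1}(0)\subset Y_0$. The map $(\theta_1,0,\psi):B\to L_2$ is homotopic to $\beta$, by a linear homotopy in the first coordinate.

On $B\cap Y_0$ the map $(0,\psi)$ takes values in $S_2$. Apply Proposition 4.3 with the roles of $X$ and $Y$ interchanged. We obtain extensions $F:X\to D^4$ of $\alpha$ and $G_0:Y_0\to D^4$ of $(0,\psi)|B\cap Y_0$ such that
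$$(F(X)\cup S_1)\cap(G_0(Y_0)\cup S_2)=\varnothing .$$

Extend $G_0$ and $(0,\psi)|B$ to a map $G:Y\to D^4$. The set $(\theta_1,G)(Y)\cup L_2$ meets $\{0\}\times D^4$ only inside $G_0(Y_0)\cup S_2$. Thus $(0,F)$ and $(\theta_1,G)$ satisfy the condition in 1.6, and Lemma 4.1(i) completes the proof. ∎

*Proof of Theorem 1.7.* Write $\alpha=(\theta,\varphi,0)$ and $\beta=(\theta',0,\psi)$. By hypothesis, $\theta$ and $\theta'$ extend to circle-valued maps on all of $X$ and $Y$. Let $X_0$ and $Y_0$ be the corresponding slices given by 2.6(ii), and put $A_0=A\cap X_0$, $B_0=B\cap Y_0$. In view of 2.3(a) and by symmetry, we may assume that $\dim_{\mathbb Q}Y\le2$.

*A model for $Y$.* By (2.5), $H^2(Y_0,B_0)$ is a torsion group. Let $m$ be the order of the coboundary of the class of $\psi|B_0$. Let $E_Y$ be the mapping cylinder of the $m$-th power map of the circle, with $S^1\subset E_Y$ as its source. Attach a disc along the target circle to obtain a contractible 2-complex $N_Y\supset E_Y$.

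By the choice of $m$, the map $\psi:B\to S^1$ extends to $B\cup Y_0\to E_Y$. It extends further to a closed neighbourhood of $B\cup Y_0$, with values in $E_Y$. Hence it extends to a map
$$\lambda_Y:Y\to N_Y$$
which sends a neighbourhood $V'$ of $Y_0$ into $E_Y$.

*A model for $X$.* Let $q$ be a prime which divides $m$. Then $H^2(Y_0,B_0)\otimes\mathbb Z_{(q)}\ne0$. By (2.5) and 2.3(d), with the roles interchanged, $\dim_{\mathbb Z/q^\infty}X\le1$. This has two consequences.

- The group $H^3(X,C)$ has no $q$-torsion, for any closed $C\subset X$.
- By (2.1), $\dim_{\mathbb Z/q}X\le2$. So $H^2(X_0,A_0)$ is $q$-divisible, by (2.5).

Thus $H^2(X_0,A_0;\mathbb Z/m)=0$. Since $\dim X_0\le2$, it follows that $\varphi:A\to S^1$ extends to a map $A\cup X_0\to E_X:=M_m$. Extend it further to a map $C\to E_X$ on a closed neighbourhood $C$ of $A\cup X_0$.

Attach a disc to $E_X$ along $S^1$ to obtain a 2-complex $N_X\simeq S^2$. The only obstruction to extending $C\to N_X$ over $X$ lies in $H^3(X,C)$. It is the coboundary of a class pulled back from $H^2(E_X)\cong\mathbb Z/m$. So it is annihilated by $m$, and therefore it vanishes. We obtain an extension
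$$\lambda_X:X\to N_X$$
of $\varphi$ which sends a neighbourhood $V$ of $X_0$ into $E_X$.

*Placing the models.* We have $H^2(E_Y,S^1)\cong\mathbb Z/m$. By Lemma 4.2, with $S_1$ and $S_2$ interchanged, there is a map $j_Y:E_Y\to D^4$ which identifies $S^1$ with $S_2$ and whose complement has fundamental group $\mathbb Z/m$. Hence the inclusion of $S_1$ extends to a map $j_X:E_X\to D^4-j_Y(E_Y)$.

Extend both maps over the attached discs. Put them into piecewise linear general position, with everything except the two circles mapped into the interior of $D^4$. Then $j_X(E_X)$ and $j_Y(E_Y)$ are still disjoint. The sets $j_X(N_X)$ and $j_Y(N_Y)$ meet in finitely many points, and at each of them exactly two 2-simplices cross transversally.

Choose points $c\ne c'$ in $S^1$. By 2.6(ii) and 4.1(i) we may assume that $\theta=c$ outside $V$ and that $\theta'=c'$ outside $V'$. Then the extensions $(\theta,j_X\lambda_X)$ of $\alpha$ and $(\theta',j_Y\lambda_Y)$ of $\beta$ take values in the polyhedra
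$$\big(S^1\times j_X(E_X)\big)\cup\big(\{c\}\times j_X(N_X)\big)\quad\text{and}\quad\big(S^1\times j_Y(E_Y)\big)\cup\big(\{c'\}\times j_Y(N_Y)\big),$$
respectively. These polyhedra meet $\partial W$ in $L_1$ and $L_2$. They meet each other only in finitely many interior points. These have the form $(c,z)$ with $z\in j_X(N_X)\cap j_Y(E_Y)$, or $(c',z)$ with $z\in j_X(E_X)\cap j_Y(N_Y)$.

Each point $(c,z)$ has a small neighbourhood $[-1,1]\times D^2\times D^2$ which the two polyhedra intersect in $\{0\}\times D^2\times0$ and $[-1,1]\times0\times D^2$. The same holds at the points $(c',z)$, with the roles reversed. Closed subsets of $X$ and $Y$ form admissible pairs. So Proposition 5.1 and Lemma 4.1(ii) remove the intersections in all these neighbourhoods. ∎

## 6. The coincidence manifold

It remains to bring arbitrary maps into a position where Theorem 1.7 applies.

**Proposition 6.1.** *Let $(X,Y)$ be admissible. Given maps $f:X\to\mathbb R^5$, $g:Y\to\mathbb R^5$ and $\varepsilon>0$, there are $\varepsilon$-approximations $f'$, $g'$ and finitely many disjoint tubes $W_i\cong S^1\times D^2\times D^2$ in $\mathbb R^5$, of diameter less than $\varepsilon$, such that*

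(i) *$f'(X)\cap g'(Y)$ lies in the union of the tubes; and*

(ii) *$f'(X)\cap W_i\subset S^1\times D^2\times0$ and $g'(Y)\cap W_i\subset S^1\times0\times D^2$ for all $i$.*

*Proof.* Fix $\delta>0$. We write $O(\delta)$ for quantities bounded by a universal multiple of $\delta$.

*Step 1: the intersection cocycle.* Since $\dim(X\times Y)\le4$, there is a map $h:X\times Y\to\mathbb R^5-\{0\}$ such that
$$h(x,y)=f(x)-g(y)\qquad\text{whenever }|f(x)-g(y)|\ge\delta .$$

Choose fine finite open covers of $X$ and $Y$ whose nerves $P$ and $Q$ have dimension $\le3$. For each vertex $v$ of $P$ and $w$ of $Q$, pick points $x_v$ and $y_w$ in the corresponding open sets. Define $f_0:P\to\mathbb R^5$ and $g_0:Q\to\mathbb R^5$ linearly by the values $f(x_v)$ and $g(y_w)$. Define $h_0:P\times Q\to\mathbb R^5$ bilinearly by the values $h(x_v,y_w)$.

If the covers are fine enough, then $h_0$ has no zeros and all simplices have images of diameter less than $\delta$. Moreover the composites of $f_0$ and $g_0$ with the canonical maps $X\to P$ and $Y\to Q$ are $\delta$-close to $f$ and $g$.

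Let $Z\subset P\times Q$ consist of the cells $\sigma\times\tau$ all of whose vertices satisfy $|f(x_v)-g(y_w)|\ge\delta$. On $Z$ we have $f_0-g_0=h_0$. For every other cell, $f_0(\sigma)\cup g_0(\tau)$ has diameter $O(\delta)$.

Perturb $f_0$ and $g_0$ slightly into general position. Then $f_0-g_0$ has no zeros on $Z$ or on the 4-skeleton of $P\times Q$. Its obstruction cocycle $\omega\in C^5(P\times Q,Z)$ assigns to a 5-cell $\sigma\times\tau$ the intersection number of $f_0(\sigma)$ and $g_0(\tau)$, up to sign. The restriction of $f_0-g_0$ to $Z$ is homotopic to $h_0|Z$ in $\mathbb R^5-\{0\}$, so it extends over $P\times Q$. Hence $\omega$ is the coboundary of a cochain $b\in C^4(P\times Q,Z)$.

A generic homotopy of $f_0$ changes $\omega$ by the coboundary of the 4-cochain which counts the intersections of the track of $\sigma$ with $g_0(\tau)$. The elementary cochain of a 4-cell $\sigma\times\tau$ is realized, with either sign, by a finger move. This move pushes a small neighbourhood in $P$ of an interior point of $\sigma$ along an arc, and then sweeps $\sigma$ across a small $(\dim\sigma+1)$-disc transverse to $g_0(\tau)$. The arc and the disc are chosen to meet the image of the $(\dim\tau)$-skeleton of $Q$ only in the centre of the disc. So no other 4-cell contributes.

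Perform the moves prescribed by $-b$, with pairwise disjoint supports in $P$. Since $b$ vanishes on $Z$, all arcs may be taken of length $O(\delta)$. We obtain a piecewise linear map $f_1$ in general position, $O(\delta)$-close to $f_0$, such that
$$f_1(\sigma)\cdot g_0(\tau)=0\qquad\text{whenever }\dim\sigma+\dim\tau=5. \tag{6.2}$$

*Step 2: avoiding the 2-skeleta.* By general position, $f_1$ and $g_0$ embed the 2-skeleta $P^{(2)}$ and $Q^{(2)}$, with disjoint images. Given a 3-simplex $\tau$ of $Q$, choose an open ball $U$ of diameter $O(\delta)$ which contains $g_0(\tau)$ and all 2-simplices of $f_1(P^{(2)})$ meeting it.

The space $U-f_1(P^{(2)})$ is simply connected, since we have removed a polyhedron of codimension at least 3. By Alexander duality and (6.2), the sphere $g_0|\partial\tau$ is nulhomologous in this space. By the Hurewicz theorem it is nulhomotopic there. So we can redefine $g_0$ on $\tau$, relative to $\partial\tau$ and within $U$, so that it misses $f_1(P^{(2)})$.

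Do this for all 3-simplices of $Q$. In the same way redefine $f_1$ on the 3-simplices of $P$ so that it misses $g_0(Q^{(2)})$. Neither operation changes the maps on the 2-skeleta. We obtain $O(\delta)$-approximations $f_2$ and $g_2$ with
$$f_2(P^{(2)})\cap g_2(Q)=\varnothing=f_2(P)\cap g_2(Q^{(2)}). \tag{6.3}$$

*Step 3: transversality.* Perturb $f_2$ and $g_2$ on the open 3-simplices so that they are smooth and generic there, while (6.3) persists. The coincidence set
$$C=\{(x,y)\in P\times Q\mid f_2(x)=g_2(y)\}$$
is compact and lies in products of open 3-simplices. By transversality it is a closed 1-manifold.

A generic map from a 3-manifold to $\mathbb R^5$ has isolated singular points, and these miss the image of the other map. There are no triple points, since $3\cdot3<2\cdot5$. Hence $C$ is embedded in $\mathbb R^5$ with image $f_2(P)\cap g_2(Q)$. Near each of its circles, $f_2(P)$ and $g_2(Q)$ are two embedded 3-manifolds which meet transversally.

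The normal bundle of such a circle in $\mathbb R^5$ is the sum of its normal bundles in the two sheets. Both summands are trivial, since simplices are orientable. Thus the circle has a tubular neighbourhood $S^1\times D^2\times D^2$ which meets $f_2(P)$ in $S^1\times D^2\times0$ and $g_2(Q)$ in $S^1\times0\times D^2$. The circle lies in the image of a single simplex, so thin tubes have diameter $O(\delta)$.

Let $f'$ and $g'$ be the composites of $f_2$ and $g_2$ with the canonical maps to the nerves. For small $\delta$ they have the required properties. ∎

*Proof of Theorem 1.4.* Given $f$, $g$ and $\varepsilon$, choose $f'$, $g'$ and the tubes $W_i$ as in Proposition 6.1. For each $i$ the pair $(f'^{-1}(W_i),\,g'^{-1}(W_i))$ is admissible. By 6.1(ii) the boundary maps satisfy the hypothesis of Theorem 1.7. Hence Lemma 4.1(ii) removes all intersections in $W_i$, without changing the maps elsewhere. The resulting maps have disjoint images and are $2\varepsilon$-close to $f$ and $g$. ∎
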